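\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\BB}{\mathcal B}
\newcommand{\LL}{\mathcal L}
\newcommand{\XX}{\mathcal X}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title{The endpoint Onsager theorem in 2D: an iteration by point vortices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct weak solutions of the two-dimensional incompressible Euler equations which belong to $C^{1/3}(\R_t\times\T^2_x)$, vanish outside a bounded time interval, and do not conserve energy. This is the endpoint of the theorem of Giri and Radu, who reached every exponent below $1/3$. On a given time interval, the local rate of dissipation can be any prescribed bounded function. The perturbations in the iteration are systems of concentrated vortices, which solve the Euler equations up to an error of very high order and are controlled through their own instability.
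\end{abstract}

\maketitle

\section{Introduction}

We study distributional solutions of the incompressible Euler equations
\begin{equation}\label{ie}
\pa_t u+\div(u\otimes u)+\na p=0,\qquad \div u=0
\end{equation}
on $\R\times\T^2$. Onsager \cite{Ons} identified $1/3$ as the H\"older exponent at which conservation of energy may fail. Above this exponent energy is conserved, by the work of Eyink \cite{Ey} and of Constantin, E and Titi \cite{CET}. By Cheskidov, Constantin, Friedlander and Shvydkoy \cite{CCFS}, a spatial modulus of continuity $o(r^{1/3})$ is already enough.

Below the threshold, the convex integration method of De Lellis and Sz\'ekelyhidi \cite{DLS} led to the three-dimensional solutions of Isett \cite{Is18} and of Buckmaster, De Lellis, Sz\'ekelyhidi and Vicol \cite{BDSV}. In two dimensions, Giri and Radu \cite{GR} constructed nontrivial solutions in $C^\gamma(\R\times\T^2)$ with compact support in time, for each $\gamma<1/3$. Du, Li and Ye \cite{DLY} prescribed the kinetic energy in the same range of exponents, and Giardi and Sz\'ekelyhidi \cite{GS} gave another approach to the theorem of \cite{GR}.

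These works do not reach the exponent $1/3$. The closest result in the literature is three-dimensional: Isett \cite{Is24} obtained the modulus $r^{1/3-\kappa(r)}$, where $\kappa(r)$ is a multiple of $(\log\log r^{-1}/\log r^{-1})^{1/2}$. Examples at borderline Besov regularity with an external force are due to Cheskidov and Peng \cite{CP}. Here we prove the endpoint statement in two dimensions.

\begin{thm}[\textbf{Main Theorem}]\label{main}
Let $T>0$ and $D\in L^\infty((0,T)\times\T^2)$. There is a weak solution $(u,p)$ of \eqref{ie} with compact support in time such that $u\in C^{1/3}(\R_t\times\T^2_x)$ and
\begin{equation}\label{lee}
\pa_t\frac{|u|^2}2+\div\Big(\Big(\frac{|u|^2}2+p\Big)u\Big)=-D\qquad\text{in }\mathcal D'((0,T)\times\T^2).
\end{equation}
\end{thm}

For $D=1$ the solution is nontrivial, and on $(0,T)$ it satisfies the strict local energy inequality. The modulus of continuity cannot be improved, by \cite{CCFS}. The class of functions $D$ cannot be enlarged, since the formula of Duchon and Robert \cite{DR} shows that the left side of \eqref{lee} is bounded for every $C^{1/3}$ solution. Adding dummy variables gives non-conservative $C^{1/3}$ solutions in every higher dimension.

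At the endpoint the frequencies of successive stages should have a fixed ratio, and no constant may be lost from one stage to the next. We achieve this by replacing the oscillatory waves of a Nash iteration with vortices which persist in time and are almost unforced. Fast vortex dipoles bounce between weaker vortices, and carry momentum and energy from place to place. Their motion is so unstable that a negligible force is enough to dictate it.

Several ingredients have precedents. Relaxed forms of the local energy balance were used by Isett \cite{Is22} and by De Lellis and Kwon \cite{DK}. Moving dipoles were introduced into convex integration by Bru\`e, Colombo and Kumar \cite{BCK}. Dorsz and Glass \cite{DG} controlled a system of point vortices by means of one additional vortex, whose path they prescribe freely. The scattering of a dipole by a vortex is classical, see \cite{Ar,AGO}, and our steering argument is modelled on the shadowing of collision chains by Bolotin and MacKay \cite{BM,Bo}. High order expansions of vortex cores appear for instance in \cite{Ga}. We also use the pair stress of Irving and Kirkwood \cite{IK}, and compactly supported solutions of the symmetric divergence equation in the spirit of Isett and Oh \cite{IO}.

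Section \ref{s:prop} states the iterative proposition, deduces theorem \ref{main} from it, and outlines its proof. Section \ref{s:vort} constructs the vortex flows. Section \ref{s:comp} compares such a flow with the flow of the previous stage, and section \ref{s:feed} keeps the two close for all time. The appendix contains the inverse of $\curl\div$ used throughout.

\section{The main iterative proposition}\label{s:prop}

\subsection{Inductive assumptions and main proposition}
After each stage we rescale, so that the smallest active length is $1$. We therefore work on $\T_L=\R^2/L\mathbb Z^2$, with estimates that are uniform in $L$. Put
\[
\alpha=\tfrac25,\qquad [v]_*=\sup_{t,\,x\ne y}\frac{|v(t,x)-v(t,y)|}{\min(|x-y|,|x-y|^{\alpha})}.
\]
We consider bounded solutions $(v,R,\rho,\phi,\ep)$ on $\R\times\T_L$ of
\begin{align}
&\pa_tv+\PP\div(v\otimes v+R)=0,\label{ER}\\
&\pa_t\rho+\div(\rho v+\phi)+R:\na v=\ep.\label{EB}
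\end{align}
Here $\PP$ is the Leray projection and $R$ is a symmetric tensor. The field $v$ is continuous, Lipschitz in $x$, divergence free and of zero mean. Since $v$ is Lipschitz, \eqref{ER} may be multiplied by $v$. With $p=-\Delta^{-1}\div\div(v\otimes v+R)$ this gives
\begin{equation}\label{LE}
\pa_t\big(\tfrac12|v|^2+\rho\big)+\div\big((\tfrac12|v|^2+p+\rho)v+Rv+\phi\big)=\ep.
\end{equation}
The inductive assumptions are
\begin{equation}\label{ind}
[v]_*\le1,\qquad |R|,|\rho|,|\phi|\le1,\qquad|\ep|\le\ep_0.
\end{equation}

\begin{prop}\label{mp}
There are integers $\Lambda,\lambda\ge2$ and constants $\ep_0,M>0$ with the following property. Let $L$ be a multiple of $100\Lambda$. Let $(v,R,\rho,\phi,\ep)$ solve \eqref{ER}--\eqref{EB}, satisfy \eqref{ind}, and vanish for $t$ outside a compact interval $I$. Then there is a solution $(v',R',\rho',\phi',\ep')$ which vanishes for $t\notin I+[-M,M]$ and satisfies
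\[
|v'-v|\le M,\qquad[v']_*\le\lambda^{1/15},\qquad|R'|,|\rho'|,|\phi'|\le\lambda^{-1},\qquad|\ep'|\le\ep_0,\qquad \ep'=\ep\ \text{ for }t\in I.
\]
\end{prop}

\subsection{Proof of the main theorem}
Dilate the torus to size $L=100\Lambda$. Let $\ep=-D$ on $[0,T]$. Extend it by a constant on $[T,2T]$, chosen to make the total integral zero, and by zero elsewhere. With $\bar\ep(t)$ its spatial mean, the tuple
\[
v_0=0,\quad R_0=0,\quad\rho_0=\int_{-\infty}^t\bar\ep,\quad\phi_0=\na\Delta^{-1}(\ep-\bar\ep)
\]
solves \eqref{ER}--\eqref{EB}. The symmetry $v\mapsto av(at,x)$ multiplies $\rho$ by $a^2$ and $\phi,\ep$ by $a^3$. Taking $a$ small, we may assume \eqref{ind}.

Apply proposition \ref{mp} and pass to
\[
(\lambda^{1/3}v',\,\lambda^{2/3}R',\,\lambda^{2/3}\rho',\,\lambda\phi',\,\ep')(\lambda^{-2/3}t,\lambda^{-1}x).
\]
This is a solution on $\T_{\lambda L}$. It satisfies \eqref{ind} because $\frac13+\frac1{15}=\alpha$, so we can iterate. In the original variables we obtain solutions with
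\[
|v_{k+1}-v_k|\le M\lambda^{-k/3},\qquad|\na v_k|\le\lambda^{2k/3},\qquad|R_k|,|\rho_k|,|\phi_k|\le\lambda^{-2k/3},
\]
and with $\ep_k=-D$ on $(0,T)$. Their supports lie in one bounded time interval, since $\sum M\lambda^{-2k/3}<\infty$. Hence $v_k$ converges uniformly to a weak solution $u$, the pressures converge in $L^2$, and \eqref{LE} gives \eqref{lee}.

For every $k$ we have $|u(t,x)-u(t,y)|\le\lambda^{2k/3}|x-y|+C\lambda^{-k/3}$, so $u\in L^\infty_tC^{1/3}_x$. Let $u_r$ be the spatial mollification at scale $r$. Then $|u-u_r|\le Cr^{1/3}$, and the equation and Schauder estimates give $|\pa_tu_r|\le Cr^{-2/3}$. Taking $r=|t-t'|$ gives the exponent $1/3$ in time.\qed

\subsection{Heuristic outline of the iteration stage}
The new vorticity consists of a constant background and of small patches of radius $\sigma$. There are $N$ patches of circulation $1$ per unit area, which we call \emph{pins}. There is also one \emph{dipole} per area $\Lambda^2$. It consists of two patches of circulations $\pm A$, at a distance comparable to $d$, where $\sigma\ll d\ll1\ll A$.

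A dipole which hits a pin can leave in any direction, depending on an impact parameter of size $d$. Each collision therefore amplifies a perturbation by a negative power of $d$. If we plan many collisions ahead, a control of size $\sigma^{100}$ makes each dipole visit any sequence of pins we choose. This is why the new stress is so small.

A dipole bouncing between two pins makes them rotate about their midpoint, at a rate proportional to $A^2$. Such rotations approximate every local rearrangement of the pins which preserves $\sum z_j$ and $\sum|z_j|^2$. For large $A$ they are much faster than the motion of $v$, and we use them to keep the new velocity within a bounded distance of $v$.

The work needed for this is drawn from the energy of the dipoles. Equation \eqref{EB} shows that, apart from the negligible source $\ep$, energy is only displaced by a bounded current. We let neighbouring dipoles exchange energy in order to undo this current. Finally, the whole vortex flow is switched on and off very slowly, at times when $v=0$.

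\subsection{Notation}
We identify $\R^2$ with $\mathbb C$, so $x^\perp=ix$. The Green function satisfies $\Delta G=\delta-L^{-2}$, and $K=\na^\perp G$. Uniformly in $L$, $|\na^mG(x)|\le C_m|x|^{-m}$ for $m\ge1$, and $G-\frac1{2\pi}\log|x|$ has bounded derivatives near $0$. By $\eta_r$ we denote a radial mollifier supported in $B_r$.

A \emph{current} is a vector-valued measure $J$, and $|J|(x)$ is its mass in $B_1(x)$. We use without comment that $\delta_x-\delta_y$ is the divergence of a unit current along a segment. Thus a measure of integral zero supported in a ball of radius $r$ is the divergence of a current in that ball, with at most $r$ times its mass. If the measure is a bounded function, the current can be taken bounded.

The \emph{moments} of a compactly supported measure are its integrals against $1,x_1,x_2,|x|^2$. A \emph{molecule} is such a measure with zero moments. Lemma \ref{inv} associates to a molecule $m$ a compactly supported symmetric tensor $\BB[m]$ with $\curl\div\BB[m]=m$. A \emph{null tensor} is a compactly supported symmetric tensor with $\curl\div B=0$. Its divergence is the gradient of a compactly supported function, so $\int B:\na V=0$ whenever $\div V=0$.

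The parameters will be fixed in the order
\begin{equation}\label{order}
N,\quad r_1,\quad(r_0,T_0),\quad\Lambda,\quad n_*,\quad\kappa,\quad A,\quad d,
\end{equation}
and $\sigma$ is a large power of $d$. The letters $r_0,r_1,\kappa,d$ denote small numbers and the others large ones.

\section{The vortex flow}\label{s:vort}

Let $z=(z_j)$ be the positions of the vortices and $\Gamma_j\in\{1,A,-A\}$ their circulations. For a dipole $(z_+,z_-)$ write $q=z_+-z_-$ and $x=(z_++z_-)/2$. A configuration is \emph{admissible} if, for a fixed constant $C_*$:
\begin{itemize}
\item[(V1)] the pins are $r_0$-separated, and each unit square contains at least two of them;
\item[(V2)] all vortices are $d/C_*$-separated, $|q|\le C_*d$, and the dipoles are $\Lambda/100$ apart;
\item[(V3)] $[\eta_1*K*\sum_{\rm pins}\delta_{z_j}]_*\le C_*$.
\end{itemize}
In this section constants may depend on $C_*$ and on all parameters in \eqref{order} except $d$. They never depend on $L$.

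\subsection{Preliminary: the far field}
The linearized vortex equations are not bounded on $\ell^\infty$ uniformly in $L$. We use instead the space $\XX$ of displacements $h=(h_j)$ modulo constants, with norm
\[
\|h\|_\XX=\sup_{j,k}\frac{|h_j-h_k|}{(1+|z_j-z_k|)^\alpha}.
\]
Put $K_1=\eta_1*K$ and $U(x)=\sum_k\Gamma_kK_1(x-z_k)$.

\begin{lem}\label{far}
The maps $z\mapsto(U(z_j))_j\in\XX$ and $z\mapsto(\na^mU(z_j))_j\in\ell^\infty$, $m\ge1$, are bounded with all their derivatives on a ball of radius $1/C$ in $\XX$ about an admissible configuration.
\end{lem}

\begin{proof}
The terms in the $n$th derivative of $\na^mU(z_j)$ are $O((1+|z_j-z_k|)^{-1-m-n+n\alpha})$. They are summable if $n\ge2$, or if $m,n\ge1$. It remains to bound, at the centre of the ball, the maps themselves and the derivative of the first one. The dipoles contribute to $U$ a field with bounded gradient and logarithmic increments. So $[U]_*\le C$ by (V3), and the higher derivatives of $U$ are absolutely convergent sums.

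The derivative of $U(z_j)$ is $\sum_k\Gamma_k\na K_1(z_j-z_k)(h_j-h_k)$. Let $\|h\|_\XX=1$, take two indices $i,j$, and put $r=1+|z_i-z_j|$. The terms with $|z_k-z_j|\le3r$ contribute $O(r^\alpha)$ to either sum. The difference of the remaining terms is
\[
\sum\Gamma_k\big(\na K_1(z_j-z_k)-\na K_1(z_i-z_k)\big)(h_i-h_k)+\Big(\sum\Gamma_k\na K_1(z_j-z_k)\Big)(h_j-h_i).
\]
The first sum is $O(r^\alpha)$. Since $K$ is harmonic away from $0$, the last sum differs by $O(1)$ from $\eta_r*\na U(z_j)$, which is bounded.
\end{proof}

The same proof applies to $\na^mU$ at points a bounded distance from $z_j$. The kernel $K-K_1$ is supported in $B_1$, so it couples each vortex to boundedly many others.

\subsection{The cores}
We replace vortex $j$ by the density $\nu_j=\Gamma_j(\pi\sigma^2)^{-1}1_{\Omega_j}$, where $\Omega_j$ is bounded by
\[
\gamma_j(\theta)=z_j+\sigma\sqrt{1+2a_j(\theta)}\,e^{i\theta}
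\]
and $a_j$ has no Fourier modes $0,\pm1$. Put $\nu=\sum\nu_j$ and $u=K*\nu$. Let $u_j^{\rm ext}$ be $u$ minus the planar Biot--Savart field of $\nu_j$, and let $F^0(z)$ be the point vortex vector field.

\begin{lem}\label{core}
Let $\sigma=d^{\,p_0}$, with $p_0$ large and then $d$ small. Near the admissible configurations there are translation invariant maps $a_j(z)$ and $F_j(z)=u_j^{\rm ext}(z_j)+O(\sigma^{1/2})$ with
\[
\|a_j\|_{C^1(\XX;C^3)}\le\sigma^{3/2},\qquad\|F-F^0\|_{C^1(\XX;\XX)}\le\sigma^{1/2}\le d^{10},
\]
and with the following property. If $\dot z=F(z)+g$, then
\begin{equation}\label{patch}
\pa_t\nu_j+\div\big((u+g_j+\xi_j)\nu_j\big)=0,
\end{equation}
where $\xi_j$ is a divergence free field, affine in $g$. This field and its first derivative in $z$ are bounded by $\sigma^{100}+\sigma^2\|g\|_\infty$.
\end{lem}

\begin{proof}
Write $\dot z_j=u^{\rm ext}_j(z_j)+f_j$. The outward flux of the moving boundary relative to the fluid is $\mathfrak r_j\,d\theta$, where
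\[
\mathfrak r_j=\sigma^2\pa_ta_j+\pa_\theta\big[(G*\nu)(\gamma_j)+\dot z_j^\perp\cdot(\gamma_j-z_j)\big].
\]
Separating the self-induced stream function gives
\begin{equation}\label{res}
\mathfrak r_j=\Gamma_jS(a_j)+\pa_\theta\big[\sqrt{1+2a_j}\,\sigma f_j^\perp\cdot e^{i\theta}\big]+\sigma^2\big(\pa_ta_j+H_j(z,a)\big).
\end{equation}
Here $\sigma^2H_j$ comes from the second order Taylor remainder of the external stream function. The operator $S$ is the usual contour dynamics operator and does not depend on $\sigma$. Its kernel is $\log|e^{i\theta}-e^{i\theta'}|$ plus a smooth function of difference quotients of $a$. So it is smooth near $a=0$, with a fixed loss of derivatives. Moreover $S(0)=0$, and Kelvin's formula reads
\[
DS(0)e^{im\theta}=\frac i{2\pi}(m-\operatorname{sgn}m)e^{im\theta}.
\]
Thus the linearization of the first two terms of \eqref{res} in $Y_j=(a_j,\sigma f_j)$ is invertible onto functions of zero mean. The unknown $a_j$ accounts for the modes $|m|\ge2$, and $f_j$ for the modes $\pm1$.

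Call a map \emph{tame} if each of its derivatives, in each $C^k$ norm in $\theta$, is bounded by $Cd^{-C}$ independently of $\sigma\le d^2$. By lemma \ref{far}, $F^0$ and $H$ are tame, and $u^{\rm ext}-F^0$ is $\sigma$ times a tame map into $\XX$. For the last two statements, note that the fields of a distant patch and of its point vortex differ by $O(\sigma|x|^{-2})$. The sum of these differences has logarithmic increments, and its derivatives in $x$ and $z$ converge absolutely.

In \eqref{res} substitute $\pa_ta=Da(z)(u^{\rm ext}+f)$. Solve $\mathfrak r=0$ by successive approximation from $Y^{(0)}=0$, inverting the linear part at each step. Every other term is at least quadratic in $Y$ or carries a factor $\sigma^2$. By induction $\sigma^{-2}Y^{(n)}$ and $\sigma^{-2n-2}(Y^{(n+1)}-Y^{(n)})$ are tame. We stop when the residual is $\sigma^{102}$ times a tame map, and put $F=u^{\rm ext}+f$.

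If $\dot z=F+g$, then $\mathfrak r_j$ is the flux of the constant field $g_j$ plus a remainder $\mathfrak r_j'$. This remainder is the sum of the residual and $\sigma^2Da_j\,g$. Take $\xi_j=-\na^\perp(\chi\,\pa_\theta^{-1}\mathfrak r_j')$, where $\chi$ is a radial cut-off at scale $\sigma$ which equals $1$ near $\pa\Omega_j$ and $0$ near $z_j$. Only finitely many tame bounds have been used, and for large $p_0$ they are all below $\sigma^{-1/4}$.
\end{proof}

The boundaries $\pa\Omega_j$ are uniformly smooth at scale $\sigma$. Hence
\begin{equation}\label{ulip}
|\na u|\le C\sigma^{-2},\qquad|u-\eta_1*u|\le C\sigma^{-1}.
\end{equation}

\subsection{The controls and the new stress}\label{ss:ctrl}
By \eqref{patch}, $u$ solves the Euler equations with the force $f=-\sum_j\nu_j(g_j+\xi_j)^\perp$. We use two controls on each dipole. \emph{Stretching} at a rate $\beta$, $|\beta|\le\sigma$, is $g_\pm=\pm\beta q/2$. \emph{Steering} is a common velocity $g_+=g_-$. Let $g^c$ denote these controls together.

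The force has to be balanced locally. Consider the stretching force on one dipole, the steering force on one dipole, or one of the forces $-\nu_j\xi_j^\perp$. We cancel its resultant and its torque by uniform forces on two \emph{designated} pins within a bounded distance, and call the sum a \emph{unit}. For steering, the designated pins are the two between which the dipole is travelling. In the other cases they are chosen arbitrarily, piecewise constant in time.

This defines the velocities $g_j$ of the pins by an affine equation. It is a contraction, because $\xi$ depends on $g$ through a factor $\sigma^2$. We obtain a controlled ordinary differential equation $\dot z=F(z)+g$, with $\|g\|_\infty\le C(\|g^c\|_\infty+\sigma^{100})$.

The curl of each unit $f_\iota$ is a molecule. With $R_u=-\sum_\iota\BB[\curl f_\iota]$, lemma \ref{inv} gives
\begin{equation}\label{Ru}
\pa_tu+\PP\div(u\otimes u+R_u)=0,\qquad|R_u|\le C\sigma^{-2}(\|g^c\|_\infty+\sigma^{100}).
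\end{equation}
The contribution of a unit to $R_u:\na u$ has integral $\int f_\iota\cdot u$, which we call its \emph{power}.

\subsection{Scattering of a dipole by a pin}
Consider in the plane one pin $z_0$ and one dipole, all three being point vortices. Put $\zeta=(z_0-x)/q$ and $Z=\zeta^2-\frac14$. The centre $c=z_0+Aq$ is constant, and the equations of motion are
\begin{equation}\label{three}
2\pi|q|^2\,\frac{\dot q}q=-\frac i{\bar Z},\qquad2\pi|q|^2\,\dot\zeta=i\Big(A+\frac{A+2\Re\zeta}{\bar Z}\Big).
\end{equation}
They conserve $|q|^2(A+2\Re\zeta)$ and the energy $A\log|q|+\log|(\zeta+\frac12)/(\zeta-\frac12)|$. Hence they conserve
\[
b=\frac A2\log\Big(1+\frac{2\Re\zeta}A\Big)-\log\Big|\frac{\zeta+1/2}{\zeta-1/2}\Big|.
\]

\begin{lem}\label{scat}
For $b>0$ there is a solution $(q_b,\zeta_b)(\tau)$ of \eqref{three} on the level $b$, smooth in $b$, such that as $\tau\to\pm\infty$
\[
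q_b=q^\pm+O(|\tau|^{-1}),\qquad\zeta_b=\frac{iA\tau}{2\pi}+\zeta^\pm(b)+O(|\tau|^{-1}),\qquad q^-=1,\quad q^+=e^{i\Theta(b)}.
\]
These expansions can be differentiated in $b$ and $\tau$, locally uniformly in $b$. There is a compact interval $I_A\subset(0,\infty)$ on which $\Theta'\ne0$ and whose image under $\Theta$ has length $4\pi$.
\end{lem}

\begin{proof}
For $\zeta=X+iY$ with $X>0$, the level set is
\[
Y^2=\frac{2X}{e^{-2b}(1+2X/A)^A-1}-\Big(X-\frac12\Big)^2.
\]
The right side tends to $+\infty$ as $X$ decreases to the zero $X_b$ of the denominator, and it is negative for large $X$. The only rest points of the $\zeta$ equation in $X\ge0$ are $\pm i\sqrt3/2$. So the level set contains an orbit from $X_b-i\infty$ to $X_b+i\infty$. We normalize time by $Y(0)=0$. The expansions follow by integrating \eqref{three}, since $1/Z$ and $X-X_b$ are $O(Y^{-2})$. Conservation of energy gives $|q^+|=1$.

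In the time $dt/(2\pi|q|^2)$, the angle $\Theta(b)$ is the integral of $-\Re(1/\bar Z)$ along the orbit. The two rest points are nondegenerate saddles of $b$ on the level $b=0$, and the integrand equals $1$ at both. As $b\to0$ the orbit passes near both of them. In Morse coordinates one sees that each passage contributes $h(b)\log(1/b)+\tilde h(b)$, with $h,\tilde h$ smooth up to $b=0$ and $h(0)>0$. The rest of the integral is smooth up to $b=0$. Hence $\Theta\to\infty$ and $\Theta'\to-\infty$ as $b\to0$.
\end{proof}

\subsection{Steering the dipoles}
An \emph{itinerary} of a dipole is a sequence of pins, and a \emph{leg} is the segment between two consecutive ones. We require that legs have positive length at most $\Lambda/1000$, and that all other pins are at distance at least $\kappa$ from them. The \emph{size} $\ell$ of a dipole is $|q|/d$ between collisions. During a collision it is the asymptotic value of $|q|/d$ on the corresponding orbit of \eqref{three}.

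\begin{prop}\label{steer}
There is an integer $W$ such that the following holds for small $d$. Let each dipole start in the middle of its first leg, aimed along it. Suppose that the itineraries are named $W$ legs in advance, and that the stretching rates and designated pins are named a time $Wd$ in advance. These choices may depend on the past.

Then the steering can be chosen so that all dipoles follow their itineraries, for as long as (V1), (V3), the separation of the dipoles, the conditions on the legs and $\frac12\le\ell\le2$ hold. After an initial time $Wd$, the steering is bounded by $\sigma^{100}$. Up to errors $O(d^{5/4})$, a leg from $z_j$ to $z_k$ takes time $2\pi d\ell|z_k-z_j|/A$, and at its middle
\[
q=id\ell\,\frac{z_k-z_j}{|z_k-z_j|}.
\]
Over one leg $\ell$ changes by $O(d^{1/4})$.
\end{prop}

\begin{proof}
Put $s=t/d$, $P=q/d$ and $\mathsf v(P)=-iAP/(2\pi|P|^2)$. In the \emph{ideal motion} the pins are at rest, and each dipole runs along its legs with velocity $\mathsf v(P)$ and constant $|P|$. Let $s_1$ bound the duration of three legs. We plan the motion on a window $0\le s\le W's_1$, follow the plan until $s=s_1$, and then plan again. Here $W'=1000p_0$, and $W$ is so large that the data are known a little beyond the window.

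\emph{Coordinates.} For each dipole, cut the window into collision intervals and flight intervals. The former are centred at the ideal collision times and have length comparable to $d^{1/4}$. We arrange that the first flight interval has length at least $d^{1/4}$. A pin is described by its position, except that we use $c=z_0+Aq$ while it is in a collision. The pin coordinates are measured in $\XX$, and all other coordinates in the supremum norm.

On a flight from $z_j$ we use $P$ and the point $x_*$ defined by $x-z_j=x_*+s\mathsf v(P)$. On a collision interval we use the four numbers $(s_*,\ell,\vartheta,b)$ defined by
\[
P=\ell e^{i\vartheta}q_b(\tau),\qquad\zeta=\zeta_b(\tau),\qquad\tau=\frac{s-s_*}{d\ell^2},\qquad b\in I_A.
\]
Here $|\tau|\le Cd^{-3/4}$. By lemma \ref{scat}, the positions of all vortices are Lipschitz functions of the coordinates, uniformly in $d$.

\emph{Equations in the coordinates.} The correction $F-F^0$, the stretching, and the effects of $\xi$ are $O(d^{10})$ in $C^1$. They will not affect any estimate below.

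In flight a dipole is at distance at least $d^{1/4}/C$ from all pins. There the $m$th derivative of the external field, taken relative to the velocity of a nearby pin, is $O(d^{-(m+1)/4})$. Passing to the time $s$ gives a factor $d$. By lemma \ref{far}, the right sides of the equations for $(x_*,P)$ are therefore $O(d^{1/2})$, with Lipschitz constant $O(d^{1/4})$, apart from steering. The same holds for the pin coordinates, since the internal interactions of a triple cancel in $\dot c$.

During a collision, the field of the vortices outside the triple has bounded derivatives near the triple. By lemma \ref{far} these depend in a Lipschitz way on the configuration. This field adds to $\dot q/q$ and to $\dot\zeta$ terms of the form
\[
h_1\qquad\text{and}\qquad h_2\zeta+h_3\bar\zeta+h_4,
\]
where the $h_m$ are bounded and are Lipschitz in the positions and in $q/|q|$. The derivative of $(b,\tau)\mapsto\zeta_b(\tau)$ and its inverse are bounded, with $\tau$-derivatives $O((1+|\tau|)^{-2})$. The same holds for $\log q_b$ and its derivatives.

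It follows that the $t$-derivatives of $(s_*,\ell,\vartheta,b)$ are $O(1+|\tau|)$. They have Lipschitz constant $O(1)$ in $\tau$ and $O(1+|\tau|)$ in the other variables. Since $\pa\tau/\pa s_*=O(1/d)$, the $s$-derivatives are $O(d^{1/4})$, with Lipschitz constant $O(1)$ in the coordinates. The interval has length $O(d^{1/4})$.

We conclude that on every interval, each coordinate differs from its initial value by a functional of the path which is $O(d^{1/2})$ and has Lipschitz constant $O(d^{1/4})$. At the ends of a collision interval $|\tau|\ge d^{-3/4}/C$. By lemma \ref{scat}, with errors of the same kind, the conditions which join a flight to collision $n$ at $z_j$ and to collision $n+1$ at $z_k$ are
\begin{equation}\label{match}
P=\ell_ne^{i(\vartheta_n+\Theta(b_n))}=\ell_{n+1}e^{i\vartheta_{n+1}},\qquad x_*=-s_{*,n}\mathsf v(P)=z_k-z_j-s_{*,n+1}\mathsf v(P).
\end{equation}

\emph{The plan on one window.} We steer each dipole only on its first flight interval, with a constant velocity normal to the leg. The total displacement $\chi$ is an unknown. The steering force has zero resultant, and balancing its torque moves pins by only $O(d\chi)$. At the end of the window we require a flying dipole to be aimed at its next pin. For a colliding dipole we require $b$ to have its ideal value.

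With the errors dropped, this boundary value problem is triangular. The pins are constant. On the first flight $P$ is given, and the conditions at the next collision determine $\chi$ and $(s_*,\ell,\vartheta)$. On each later flight, \eqref{match} determines $P$, $x_*$, $\Theta(b_n)$ and $(s_*,\ell,\vartheta)_{n+1}$ from $(s_*,\ell,\vartheta)_n$. For each collision we fix once and for all a value of $\Theta(b_n)$ modulo $2\pi$ well inside $\Theta(I_A)$. This determines $b_n$.

All these steps are smooth with uniformly bounded inverses, and each dipole has boundedly many of them. The contraction principle, on the ball of radius $d^{1/3}$ about the ideal solution, now gives an exact solution. It lies within $O(d^{1/2})$ of the ideal one. This proves the assertions about a single leg.

\emph{Smallness of the steering.} Compare the new plan with the previous one, whose steering has ended. The old plan has the same initial state. On the common part of the windows it lies in the same ball, and solves the same equations with $\chi=0$. Let $\Delta(s)$ be the largest difference between the two plans, in the $\chi$'s and in the coordinates up to time $s$. By the triangular structure, these unknowns are determined by the equations up to time $s+s_1$. Hence
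\[
\Delta(s)\le Cd^{1/4}\Delta(s+s_1),\qquad s\le(W'-3)s_1.
\]
Iterating gives $|\chi|\le Cd^{(W'-3)/4}$. The steering velocity is at most $d^{-5/4}|\chi|\le\sigma^{100}$.
\end{proof}

\subsection{Rotations of pairs}
From now on
\[
\eta=\eta_{r_0/20},\qquad\bar u=\eta*u,\qquad\hat u=\eta*\bar u.
\]
By Newton's theorem $u-\hat u=\na^\perp G_s*\nu$, where $G_s$ is radial, is supported in $B_{r_0/10}$, and differs from $\frac1{2\pi}\log|x|$ by a smooth function.

Any two pins at distance at most $\Lambda/1000$ are joined by a \emph{chain} of permitted legs. To find it, split a segment at a third pin whenever that pin is within $\kappa$ of it. Both pieces are shorter by at least $r_0/2$, so this stops after boundedly many steps. All legs of the chain make an angle $O(\kappa)$ with the original segment. Here and in the next lemma, the constant in $O(\kappa)$ does not depend on $\kappa$, $A$ or $d$.

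\begin{lem}\label{rot}
Let a dipole run back and forth along chains from $z_j$ to $z_k$ for a time $O(A^{-2})$. In integrated form, and up to errors $O(\kappa)+Cd^{1/4}$,
\[
\dot z_k=\hat u(z_k)+\frac{iA^2}{2\pi}\frac{z_k-z_j}{|z_k-z_j|^2},\qquad\dot z_j=\hat u(z_j)+\frac{iA^2}{2\pi}\frac{z_j-z_k}{|z_k-z_j|^2}.
\]
Pins which are not an end of such a chain satisfy $\dot z_l=\hat u(z_l)$ in the same sense.
\end{lem}

\begin{proof}
Attach each dipole to the nearer end of its leg, and replace that pin $z_l$ by $z_l+Aq$. The short range interactions within the triple cancel, and those with other pins are $O(d)$. So the modified positions move with velocity $\hat u+O(d)$.

At the middle of a leg, the amount $Aq$ passes from its first pin to its last. In one round trip $z_k$ therefore gains $2iAd\ell(z_k-z_j)/|z_k-z_j|$, the pin $z_j$ loses the same amount, and the intermediate pins gain nothing. The trip takes time $4\pi d\ell|z_k-z_j|/A$. All this holds with relative error $O(\kappa)+Cd^{1/4}$. Summing over the trips gives the claim.
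\end{proof}

In the time $A^2t$, the pair thus turns counterclockwise about its midpoint with angular velocity $1/(\pi|z_k-z_j|^2)$. This changes the counting measure of the pins by a molecule. The next lemma shows that there is no other constraint.

\begin{lem}\label{word}
Given $n_0,r,\delta>0$, there are $T_0,r_0>0$ with the following property. Consider at most $n_0$ points in a disc of radius $n_0$, at least three of which are called movable. Prescribe new positions for the movable points, with the same values of $\sum z_j$ and $\sum|z_j|^2$. Suppose that both configurations are $r$-separated. Then at most $T_0$ rotations of movable pairs, of total duration at most $T_0-1$ in the time $A^2t$, bring the points within $\delta$ of the new positions. All points stay $2r_0$-separated.
\end{lem}

\begin{proof}
Put the origin at the centre of mass of the $n$ movable points. Both configurations lie on one sphere in $\mathsf H=\{z\in\mathbb C^n:\sum z_j=0\}$. A rotation is the map $\exp(i\theta\Pi_{jk})$, where $\Pi_{jk}$ is the orthogonal projection onto $e_j-e_k$. The $\Pi_{jk}$ span the real symmetric operators on $\mathsf H$, and their commutators span the antisymmetric ones. So the $i\Pi_{jk}$ generate the Lie algebra of the unitary group of $\mathsf H$. Rotations are periodic, so some finite product of rotations by positive angles maps the first configuration to the second.

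A collision during the rotation of $(z_j,z_k)$ requires $(z_j-z_l)\cdot(z_k-z_l)=0$ for a third point $z_l$. This polynomial is not identically zero on the sphere, as one sees by taking $z_j=z_k$. Hence our product is free of collisions for all starting points outside a proper algebraic subset.

By Krener's theorem \cite{Kr}, the set reached from a point in arbitrarily small positive time by a bracket generating family has nonempty interior. Short preliminary rotations therefore lead to a nearby point outside that subset, and from there our product ends within $\delta/2$ of the target. The same sequence of angles works, with error $\delta$, for all nearby data. Compactness gives $T_0$ and $r_0$.
\end{proof}

\section{Comparison of the two flows}\label{s:comp}

Constants in this section do not depend on $L,\Lambda,\kappa,A,d$. We write $\|\cdot\|$ for the norm of $C^{7/2}(\T_L)$. We assume that the controls are at most $\sigma^{85}$, as they will be.

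\subsection{Preliminary: spatial mollification}

\begin{lem}\label{moll}
Let $(v,R,\rho,\phi,\ep)$ be as in proposition \ref{mp} and let $v_1=\eta_1*v$. There is a solution $(v_1,R_1,\rho_1,\phi_1,\ep)$ of \eqref{ER}--\eqref{EB}, supported in $I$, such that $\rho_1$, $\phi_1$, and each $C^k$ norm of $\na v_1$ and $R_1$ are bounded by absolute constants.
\end{lem}

\begin{proof}
Let $\langle\cdot\rangle$ be the average in $y$ against $\eta_1(x-y)$, and put $\tilde v=v(y)-v_1(x)$. Set $R_1=\langle R+\tilde v\otimes\tilde v\rangle$. Mollify \eqref{LE} and subtract the energy identity of $v_1$. This gives \eqref{EB}, with source $\langle\ep\rangle$, for
\[
\rho_1=\langle\rho+\tfrac12|\tilde v|^2\rangle,\qquad\phi_1=\langle\phi+(\rho+\tfrac12|\tilde v|^2+p+R)\tilde v\rangle.
\]
The difference $\ep-\langle\ep\rangle$ is the divergence of a bounded field, which we add to $\phi_1$.

Since $\langle\tilde v\rangle=0$, it remains to bound the mean oscillation of $p$ on $B_1(x)$. In the formula for $p$ we may replace $v$ by $v-v(x)$. The part of the source in $B_2(x)$ is handled by the $L^2$ estimate for $\Delta^{-1}\div\div$. The rest contributes at most $C\int_{|y|>1}|y|^{2\alpha-3}dy<\infty$.
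\end{proof}

\subsection{The mollified vortex flow}
The short range energy of the vortices is $-\frac12\sum_{j,k}\iint G_s(x-y)\nu_j(x)\nu_k(y)$. Let $e_j$ be the diagonal term of pin $j$. Let $E_i$ be the sum of all terms involving dipole $i$, whose midpoint is $x_i$. There are no other terms. After subtracting constants which depend only on the parameters,
\begin{equation}\label{Ei}
|e_j|\le\sigma,\qquad|\dot e_j|\le1,\qquad E_i=\frac{A^2}{2\pi}\log\ell_i+o(1)\quad\text{as }d\to0.
\end{equation}
The first two bounds follow from lemma \ref{core}, and the last from the energy integral of \eqref{three}.

\begin{lem}\label{cg}
Suppose that $|\na\bar u|\le C_1$. For $A$ large and then $d$ small, $\bar u$ solves \eqref{ER} with a stress $\bar R=\bar R_0+\sum_i\bar R_i$. Here $\|\bar R_0\|\le C$, and $\bar R_i$ is supported within a bounded distance of $x_i$, with $\|\bar R_i\|\le C(r_0)A^2$. Moreover $|\dot E_i|\le CA^2$ and
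\begin{equation}\label{cge}
\bar R:\na\bar u+\sum_i\dot E_i\delta_{x_i}+\sum_j\dot e_j\delta_{z_j}=R_u:\na u+\div J,
\end{equation}
for a current satisfying
\begin{equation}\label{J}
|J|(x)\le C+CA^2\sum_i(1+|x-x_i|)^{-3}.
\end{equation}
The constant $C$ depends only on $r_0$ and $C_1$.
\end{lem}

\begin{proof}
The vorticity $\eta*\nu-N$ is bounded in every $C^k$, since a dipole contributes $O(Ad)$. So all derivatives of $\bar u$ are bounded. Put $u_s=u-\hat u$. Mollifying the vorticity equation shows that $\bar u$ solves the Euler equations with force
\[
\int\eta(x-y)\big(\bar u(x)-\hat u(y)\big)^\perp\nu(y)\,dy+\eta*\big((\na G_s*\nu)\nu\big)-\div(\eta*R_u).
\]

For fixed $y$, the first integrand has zero resultant and zero power against $\bar u$, because $\hat u=\eta*\bar u$. It has zero torque, because $x\eta(x)$ is a gradient and $\div\bar u=0$. By lemma \ref{inv} it is given, modulo a gradient, by a smooth bounded stress supported near $y$. The product of this stress with $\na\bar u$ has integral zero. Integration in $y$ gives stresses and currents of size $C$ for the pins and $CA$ for the dipoles.

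The second force is minus the divergence of the mollification of the symmetric tensor
\[
\frac12\iint\na G_s(x-y)\otimes(x-y)\int_0^1\delta_{y+s(x-y)}\,ds\ \nu(x)\nu(y)\,dx\,dy.
\]
This is a sum over \emph{clusters}: a single pin, or a dipole together with the pin within the range of $G_s$, if there is one. Since $|x||\na G_s(x)|\le C$, these contribute $C(r_0)$ and $C(r_0)A^2$ respectively. The integral of the stress of a cluster against $\na\bar u$ is $\int(\na G_s*\nu)\cdot\hat u\,\nu$, taken over the cluster.

By \eqref{patch}, the short range energy of the cluster has derivative
\[
-\int(\na G_s*\nu)\cdot u\,\nu+\int f\cdot u_s.
\]
Here $u$ can be replaced by $\hat u$, because $u_s$ is orthogonal to $\na G_s*\nu$. So this derivative and the work of the cluster's stress add up to $\int f\cdot u_s$. In particular $|\dot E_i|\le CA^2$.

Finally, a unit $f_\iota$ contributes $\int f_\iota\cdot\hat u$ to the integral of $(\eta*R_u):\na\bar u$. Together with its share of $\int f\cdot u_s$, this is its power. Thus, apart from $\div J$, the two sides of \eqref{cge} differ by a sum of localized measures of integral zero. Their masses are consistent with \eqref{J}.
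\end{proof}

\subsection{A potential for the difference}
Put
\[
w=\bar u-v_1,\qquad V=\tfrac12(\bar u+v_1),\qquad D_t=\pa_t+V\cdot\na.
\]
The operator $\PP\div$ on symmetric tensors has a kernel $\mathcal K(x)=O(|x|^{-3})$, which is integrable at infinity. So $w$ stays bounded if we can write $w=\PP\div B$ with $\|B\|$ bounded. For a symmetric tensor $B$ define
\[
w_y(x)=\mathcal K(x-y)B(y),\qquad V_y(x)=V(x)-V(y),\qquad\mathcal C(B)=\int(V_y\otimes w_y+w_y\otimes V_y)\,dy.
\]

\begin{lem}\label{comp}
Suppose that $w=\PP\div B$ at some time, and let $B$ evolve by
\begin{equation}\label{Beq}
D_tB=R_1-\bar R-\mathcal C(B).
\end{equation}
Then $w=\PP\div B$ at later times. As long as $\|B\|\le C_1$, we have $|w|+[V]_*+\|\mathcal C(B)\|\le C$ and
\begin{equation}\label{cross}
D_t(-B:\na V)=\bar R:\na\bar u-R_1:\na v_1+\div J,
\end{equation}
with $J$ satisfying \eqref{J}. The constant $C$ depends only on $r_0$ and $C_1$.
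\end{lem}

\begin{proof}
The bound on $B$ controls $w$ and $\na w$. Hence it controls $[V]_*$ and, as above, all derivatives of $V$. The part of $\mathcal C$ with $|x-y|\lesssim1$ is the commutator of $V$ with a first order multiplier. It is a pseudodifferential operator of order zero, and so is bounded on $C^{7/2}$. The kernel of the other part is $O(|x-y|^{\alpha-3})$ together with its derivatives, and so is integrable.

Since $\div(V(y)\otimes w_y+w_y\otimes V(y))=V(y)\cdot\na w_y$, equation \eqref{Beq} implies that $\tilde w=\PP\div B$ solves
\[
\pa_t\tilde w+\PP\div(V\otimes\tilde w+\tilde w\otimes V)=\PP\div(R_1-\bar R).
\]
The field $w$ solves the same linear equation, so $w=\tilde w$.

Let $\mathcal T=\na^{\rm sym}\PP\div$. This operator is symmetric, with an even kernel of size $O(|x|^{-4})$. The field $V$ solves \eqref{ER} with stress $R_V=\frac12(\bar R+R_1)+\frac14w\otimes w$. Therefore
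\[
(D_t\na^{\rm sym}V)(y)=-\mathcal T(V_y\otimes V_y)(y)-\mathcal TR_V(y),
\]
and
\[
D_t(-B:\na V)=(\bar R-R_1):\na V+B:\mathcal TR_V+\mathcal C(B):\na V+Q,\qquad Q(y)=\int V_y\otimes V_y:\na w_y\,dx.
\]

We claim that $B:\mathcal TR_V$ can be replaced by $R_V:\mathcal TB=R_V:\na w$. Their difference is the divergence of
\[
-\int\!\!\int_0^1h\ B(x+sh):\mathcal T(h)R_V(x-(1-s)h)\,ds\,dh.
\]
For $|h|\lesssim1$ this is controlled by local $C^2$ norms. For $|h|\gtrsim1$ it converges absolutely, and the part coming from $\bar R_i$ is $O(A^2(1+|x-x_i|)^{-3})$. This proves the claim. After the replacement, the first two terms add up to
\[
\bar R:\na\bar u-R_1:\na v_1+\tfrac18\div(|w|^2w).
\]

For the last two terms we use the identity
\[
(V_y\otimes w_y+w_y\otimes V_y):\na V_y+V_y\otimes V_y:\na w_y=\div j_y,\qquad j_y=\tfrac12|V_y|^2w_y+(V_y\cdot w_y)V_y.
\]
It shows that, for a test function $\theta$,
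\[
\int\theta\,(\mathcal C(B):\na V+Q)=-\iint\na\theta(x)\cdot j_y(x)+\iint(\theta(y)-\theta(x))\,V_y\otimes V_y:\na w_y.
\]
Put $r=|x-y|$. Both $|j_y|$ and $r|V_y|^2|\na w_y|$ are bounded by $Cr^{-3}\min(r^2,r^{2\alpha})$. This is integrable at $0$, so the diagonal contributes nothing, as one checks by mollifying $\mathcal K$. It is integrable at infinity because $\alpha<\frac12$. Hence these terms are the divergence of a current of bounded local mass.
\end{proof}

At any instant we may subtract null tensors from $B$. This does not change $w$. It changes $B:\na V$ by the divergence of a localized current of comparable size.

\section{The feedback}\label{s:feed}

We now choose the itineraries. By $o(1)$ we mean a quantity which is made arbitrarily small by taking $\kappa$ small, then $A$ large, and then $d$ small. It is uniform in $L$, in time, and in the given solution. Constants in $O(\cdot)$ are absolute unless the argument involves $A$ or $d$.

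\subsection{Standard sets, periods and cycles}
A finite subset of a unit square $Q$ is \emph{standard} if its points are at distance at least $N^{-1/2}/10$ from $\pa Q$ and from each other, with two exceptions. These are a pair $\{a'\pm r_1\}$ and a \emph{marked triple} $\{a-r_1,a+r_1,a+2r_1\}$. Here $r_1\ll N^{-1}$.

\begin{lem}\label{std}
Let $N$ be large. Prescribe moments about the centre of $Q$, with integer mass, which differ from those of $N1_Q$ by at most $h\le N^{3/4}$. There is a standard set whose counting measure $\nu_Q$ has these moments. For every rectangle $S$ it satisfies
\[
\|(\nu_Q-N1_Q)1_S\|_{(C^1)^*}=O(h+N^{1/2}),
\]
and this estimate survives displacements of the points by $N^{-1/2}$.
\end{lem}

\begin{proof}
Let $n$ be the mass. Divide $Q$ into $\lceil\sqrt n\,\rceil^2$ equal squares and take their centres. Replace two of them by the pair and the triple, and delete $O(N^{1/2})$ others so that $n$ points remain. Move each centre $a$ by $\sum_mt_m\chi(a)\na p_m(a)$, where $p_m=x_1,x_2,|x|^2$ and $\chi\ge0$ is a fixed bump function in $Q$. The derivative of the three moments in $t$ is $N$ times a matrix close to the positive definite matrix $(\int\chi\na p_m\cdot\na p_{m'})$. The inverse function theorem gives a solution with $|t|=O((h+N^{1/2})/N)$. The estimate follows by comparison with the grid.
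\end{proof}

We take $r_0,T_0$ from lemma \ref{word}, with $n_0=N^3$, $r=r_1/4$ and $\delta=r_1^3$. The lemma will be applied to the pins of two touching unit squares. Their moment of inertia is $O(N)$, so they stay within distance $O(N^{1/2})$. The other pins in this range are treated as immovable points.

A \emph{free pair} consists of two pins at a distance between $r_1$ and $3r_1$, with no other pin within $20r_1$ of their midpoint. A dipole \emph{idles} by rotating a free pair. Time is divided into \emph{periods}. A long period lasts $T_0A^{-2}$ and a short one $30r_1^2A^{-2}$. In a period each dipole travels to some site, performs some rotations there (possibly none), and idles nearby for the remaining time. The journey takes time $O(d)$, as does the delay required by proposition \ref{steer}. Their effects are $o(1)$.

A \emph{cycle} is a fixed sequence of periods, described below. Its length is $\Delta=O(A^{-2})$. Within a cycle we use the Lagrangian coordinates of $V$ which agree with $x$ at its start. They preserve area, and on bounded sets they are translations up to $o(1)$ in every $C^k$. In these coordinates, \emph{cells} are the squares of the unit lattice, and \emph{territories} are the squares of side $\Lambda$ centred on $\Lambda\mathbb Z^2$. At the start of the cycle each dipole $i$ will be assigned its own territory $S_i$, within distance $4\Lambda$.

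\subsection{The new energy balance}\label{ss:bal}
We first choose the stretching rates, in order to obtain \eqref{EB} for $u$. Constants in this subsection may depend on all parameters but $d$.

Suppose that at the start $t_0$ of a cycle we have a function $\rho_u$ with $|\rho_u|\le X\le\sigma^{88}$. Let $\bar\rho_i$ be its mean on $S_i$. After the delay $O(d)$, stretch dipole $i$ until the end of the cycle at the rate given by
\[
\beta_iA^2\Delta/2\pi=\Lambda^2\bar\rho_i.
\]
The stretching force has resultant $-A\beta_iq^\perp$, and a free dipole has velocity $-Aq^\perp/(2\pi|q|^2)$. So the power of this unit is $\beta_i(A^2/2\pi+o(1))$, except during the fraction $O(d^{1/4})$ of the time when one of its vortices is in a collision. At those times the power is at most $C|\beta_i|$. By \eqref{ulip} and lemma \ref{core}, every other unit has power at most $C(\sigma X+\sigma^{99})$.

Assign the stretching unit of dipole $i$ to $S_i$, and every other unit to a nearby territory. Let $\mathsf W_i(t)$ be the total power assigned to $S_i$. On $S_i$ define
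\[
\rho_u(t)=\bar\rho_i+\Big(1-\frac{t-t_0}\Delta\Big)(\rho_u(t_0)-\bar\rho_i)+\Lambda^{-2}\int_{t_0}^t\Big(\int_{S_i}\ep-\mathsf W_i\Big).
\]
Put $\ep_0=\sigma^{90}$. At the end of the cycle $|\rho_u|\le X/2+C\sigma^{90}$. Starting from $\rho_u=0$, we thus have $X\le C\sigma^{90}$ in every cycle.

The function $D_t\rho_u+R_u:\na u-\ep$ is a sum over $i$ of functions of integral zero. These are bounded by $C\sigma^{86}$ and supported in balls of radius $C\Lambda$. So it is the divergence of a field bounded by $C\sigma^{86}$. Since $|u-V|\le C\sigma^{-1}$, we obtain
\begin{equation}\label{uEB}
\pa_t\rho_u+\div(\rho_uu+\phi_u)+R_u:\na u=\ep,\qquad|R_u|,|\rho_u|,|\phi_u|\le\sigma^{80}.
\end{equation}

\subsection{The state at the start of a cycle}
Each dipole has a \emph{home} $y_i$, which moves with $V$. The energy of the dipoles is accounted for by the measure
\begin{equation}\label{Ldef}
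\LL=-B:\na V+\sum_iE_i\delta_{y_i}+\sum_je_j\delta_{z_j}+\rho_u-\rho_1-c_0,
\end{equation}
where $c_0$ is a constant. Combine \eqref{cge}, \eqref{cross}, \eqref{uEB} and lemma \ref{moll}. The source $\ep$ cancels, and
\begin{equation}\label{Leq}
D_t\LL=\sum_i\dot E_i(\delta_{y_i}-\delta_{x_i})+\div J,\qquad J\text{ as in \eqref{J}}.
\end{equation}

Let $\nu_p$ be the counting measure of the pins. We shall propagate the following properties from the start of one cycle to the next. Here $S$ is an arbitrary unit square. The constant $C_0$ depends only on $N,r_1,r_0,T_0$, and $C_\Lambda$ depends also on $\Lambda$.
\begin{itemize}
\item[(I1)] The pins are $r_1/2$-separated, every disc of radius $2$ contains a free pair, and $\|(\nu_p-N)1_S\|_{(C^1)^*}\le N^{2/3}$.
\item[(I2)] $w=\PP\div B$, with $\|B\|\le C_0$ and $\|B\|_{L^1(S)}\le N^{2/3}$.
\item[(I3)] Each dipole idles within distance $5$ of its home. The homes are $\Lambda/2$-separated. The torus has a partition into sets of area $\Lambda^2$ and diameter at most $2\Lambda$, each containing one home.
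\item[(I4)] $|E_i|\le C_\Lambda$, and $\LL$ is the divergence of a current of local mass at most $C_\Lambda$.
\end{itemize}

\begin{prop}\label{cycle}
The parameters \eqref{order} can be chosen so that, whenever (I1)--(I4) hold at the start of a cycle, the motion can be continued through the cycle and (I1)--(I4) hold at its end. Throughout the cycle, $\|B\|$ is bounded independently of $\kappa,A,d$.
\end{prop}

The proof occupies the next four subsections.

\subsection{The effect of one period}
In one period $\int\|\bar R_i\|\,dt\le C(r_0)T_0$, while the other terms in \eqref{Beq} integrate to $o(1)$. Similarly $\int|\dot E_i|\,dt$ is bounded independently of $A$. A continuity argument shows that $\|B\|$ and $|E_i|$ stay bounded during the cycle, independently of $\kappa,A,d$. This gives (V3), and by \eqref{Ei} it gives $\ell_i=1+o(1)$.

Since $\hat u-V$ is bounded, lemma \ref{rot} shows that the pins perform the chosen rotations in Lagrangian coordinates, up to $o(1)$. So (V1) holds. The schedule below keeps the dipoles $\Lambda/100$ apart. Hence proposition \ref{steer} applies throughout.

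Let $m_i$ be the molecule by which the exact rotations of dipole $i$ change $\nu_p$. We claim that at any time of the period
\begin{equation}\label{per}
B=B_{\rm start}+\sum_i\BB[\eta*m_i]+\sum_iB_i^0+o(1)\quad\text{in }C^{7/2}.
\end{equation}
Here $B_i^0$ is a null tensor supported within $O(N^{1/2})$ of the site of dipole $i$, and bounded in terms of $N,r_0,T_0$.

Indeed, \eqref{Beq} gives $B=B_{\rm start}+\sum B_i+o(1)$, where $B_i$ is the time integral of $-\bar R_i$ after the journey. For large $\Lambda$ the $B_i$ have disjoint supports. On the other hand $\curl\div B=\eta*\nu-N-\curl v_1$ has changed by $\sum\eta*m_i+o(1)$. Hence $\curl\div B_i=\eta*m_i+o(1)$ in $C^{3/2}$. Take $B_i^0=B_i-\BB[\curl\div B_i]$, and \eqref{per} follows.

A tensor which is null in Lagrangian coordinates is, by lemma \ref{inv}, within $o(1)$ of one which is null in the original coordinates. So we may, and do, remove the $B_i^0$ after each period. In the same way we merge successive contributions of one free pair, or of one marked triple, into a single term $\BB[\eta*m]$. Here $m$ is their total change, which has mass $O(1)$.

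\subsection{First phase: new homes}
The sets in (I3) and the new territories are two partitions of the torus into sets of equal area. By Hall's theorem they can be matched so that matched sets intersect. This assigns the territories $S_i$. The new home $y_i$ is the centre of $S_i$.

Within $\Lambda/10$ of each new home choose a parking point at distance at least $\Lambda/20$ from the present positions of all dipoles. Colour the territories with $400$ colours, so that homes of the same colour are $20\Lambda$ apart. In $400$ short periods, one colour at a time, the dipoles travel to their parking points. They make detours of radius $\Lambda/50$ around the other starting and parking points. In one more short period they all go home. In \eqref{Ldef} we now move each $E_i$ to the new home. This adds a current of local mass bounded in terms of $\Lambda$ and $C_\Lambda$.

\subsection{Second phase: rearranging the pins}
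Let $\theta_Q$ be a smooth partition of unity, with $\theta_Q$ supported within $1/10$ of the cell $Q$. At the start of this phase
\[
\curl\div B=\sum_Q\mu_Q,\qquad\mu_Q=\eta*((\nu_p-N)1_Q)-\theta_Q\big(\curl v_1+o(1)\big).
\]
Define
\[
\tilde\mu_Q=\mu_Q-\curl\div(\theta_QB),\qquad\mu_{QQ'}=\theta_{Q'}\tilde\mu_Q-\theta_Q\tilde\mu_{Q'}.
\]
Then $\mu_{QQ'}$ is antisymmetric in $(Q,Q')$ and vanishes unless the cells touch. Since $\sum\tilde\mu_Q=0$, we have $\sum_{Q'}\mu_{QQ'}=\tilde\mu_Q$. By (I1) and (I2), the moments of $\mu_{QQ'}$ are $O(N^{2/3})$. Choose smooth bump functions $\psi_{QQ'}=-\psi_{Q'Q}$ of size $O(1)$ such that $\psi_{QQ'}-\mu_{QQ'}$ has integer mass.

We treat each pair of touching cells once, in one long period. We replace the pins of $Q$ and of $Q'$ by standard sets. Their counting measures change by $m_{QQ'}$ and $m_{Q'Q}$, and we choose the moments of the standard sets so that
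\begin{equation}\label{gam}
\gamma_{QQ'}=\mu_{QQ'}+\eta*m_{QQ'}-\psi_{QQ'}
\end{equation}
and $\gamma_{Q'Q}$ are molecules. The required moments are within $O(N^{2/3})$ of the uniform ones, so lemma \ref{std} applies. By antisymmetry the total moments of the two cells are unchanged, so lemma \ref{word} performs the replacement up to $\delta$.

Let $m_{QQ'}$ now denote the change produced by the exact rotations. The errors in its moments are $O(N\delta)=O(1)$, and they are antisymmetric. We absorb them in $\psi_{QQ'}$, so that \eqref{gam} is still a molecule.

Dipole $i$ goes through the cells of $y_i+[0,\Lambda]^2$ along a path of adjacent cells. It pairs each cell with its right neighbour and its three upper neighbours. All dipoles follow the same pattern, so they stay about $\Lambda$ apart. They then return home in short periods, moving at most $\Lambda/4$ in each.

Put $\mu_Q^{\rm new}=\mu_Q+\sum_{Q'}\eta*m_{QQ'}$. We have the two identities between molecules
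\[
\mu_Q^{\rm new}-\sum_{Q'}\psi_{QQ'}=\curl\div(\theta_QB)+\sum_{Q'}\gamma_{QQ'},\qquad\gamma_{QQ'}+\gamma_{Q'Q}=\eta*(m_{QQ'}+m_{Q'Q}).
\]
In view of \eqref{per}, they show that after the removal of further bounded, localized null tensors
\begin{equation}\label{Bnew}
B=\sum_Q\BB\Big[\mu_Q^{\rm new}-\sum_{Q'}\psi_{QQ'}\Big]+(\text{contributions of idling})+o(1).
\end{equation}
The first identity also shows that $\mu_Q^{\rm new}$ has moments $O(1)$. So the last standard set placed in $Q$ had $h=O(1)$. By lemmas \ref{std} and \ref{inv}, the two quantities bounded by $N^{2/3}$ in (I1) and (I2) are now $O(N^{1/2})$. We fix $N$ so that they are below $N^{2/3}/2$.

Moreover \eqref{Bnew} bounds $\|B\|$ in terms of $N$ and $r_0$ alone. In the third phase only free pairs and marked triples will be rotated, which adds $O(1)$ molecules of mass $O(1)$ per cell. We choose $C_0$ to allow for this. Then (I1) and (I2) hold after each remaining period of the cycle.

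\subsection{Third phase: returning the energy}
In this subsection $C$ does not depend on $\Lambda$, $C_\Lambda$ or $n_*$.

\emph{An exchange of energy.} Turn the pair $a\pm r_1$ of a marked triple by a right angle. This takes time $2\pi^2r_1^2A^{-2}$ and so fits in a short period. The product of the distances to the third pin goes from $3r_1^2$ to $5r_1^2$. So the mutual energy of the triple decreases by
\[
E_*=\frac1{2\pi}\log\frac53,
\]
up to $O(\delta/r_1)=O(r_1^2)$. A second quarter turn restores the triple as a set.

Consider the planar point vortex energy $-\frac1{2\pi}\sum_{j<k}\Gamma_j\Gamma_k\log|z_j-z_k|$ of a dipole together with the triple, or the free pair, which it is rotating. It is changed only by the field of the other vortices. The rate is at most $(2A+3)^2$ times the Lipschitz constant of that field near the group.

This Lipschitz constant is bounded in terms of $N$ alone. Indeed, the $O(N)$ nearby pins are at distance at least $N^{-1/2}/20$. The gradient of $\eta_1*\bar u$ is controlled by $\sup_S\|B\|_{L^1(S)}$, which is $O(N^{1/2})$ after the removal of null tensors. So in a short period the energy of the group changes by at most $C(N)r_1^2$.

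By \eqref{Ei}, the first quarter turn therefore raises $E_i$ by $E_*$, the second lowers it by $E_*$, and idling leaves it unchanged. All three statements hold up to $C(N)r_1^2+o(1)$. If two different dipoles perform the two quarter turns, the energy $E_*$ passes from one to the other.

\emph{Fluxes.} By (I4) and \eqref{Leq}, we have $\LL=\div\mathcal J$ at the start of this phase. The local mass of $\mathcal J$ is bounded in terms of $\Lambda$ and $C_\Lambda$. We keep adding to $\mathcal J$ the currents from \eqref{Leq} and from the removal of null tensors.

Let $\theta$ be smooth and even, equal to $1$ on $[-\frac14,\frac14]$, supported in $[-\frac34,\frac34]$, and such that $\theta(s)+\theta(s-1)=1$ on $[0,1]$. Let $\theta_i$ be the tensor product $\theta\otimes\theta$, dilated by $\Lambda$ and centred at $y_i$. For neighbouring homes $y_{i'}=y_i+\Lambda e$ put
\[
\Phi_{ii'}=-\int_{(x-y_i)\cdot e>0}(e\cdot\na\theta_i)\,e\cdot d\mathcal J.
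\]
Then $\Phi_{ii'}=-\Phi_{i'i}$ and $\langle\LL,\theta_i\rangle=\sum_{i'}\Phi_{ii'}$. A current along the edge, with divergence $E_*(\delta_{y_i}-\delta_{y_{i'}})$, raises $\Phi_{ii'}$ by $E_*$ and changes the flux of no other edge. An arbitrary current changes $\Phi_{ii'}$ by $O(\Lambda^{-1})$ times its mass in $B_{2\Lambda}(y_i)$.

\emph{Rounds.} Fix a marked triple next to the midpoint of each edge. In a \emph{round} we transfer $E_*$ from $i'$ to $i$ on every edge where $\Phi_{ii'}\le-E_*$ at the start of the round. We take the four directions $e$ in turn. All dipoles go to $y_i+\Lambda e/2$, and those which are to receive energy make the first quarter turn. All then go to $y_i-\Lambda e/2$, and make the second quarter turn if the first has been made there. All then go home. They move by $\Lambda/4$ in each short period, so a round has $O(1)$ periods.

We represent $\dot E_i(\delta_{y_i}-\delta_{x_i})$ by a current along the edge, plus a current of bounded length near $x_i$. The currents along the edges produce the intended change of each flux, with error $C(N)r_1^2+o(1)$. By \eqref{J}, all the other currents of a round have mass at most $C+o(1)$ in $B_{2\Lambda}(y_i)$. So the total error in each flux is at most
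\[
C(N)r_1^2+C\Lambda^{-1}+o(1)\le E_*/2.
\]
This fixes $r_1$, and afterwards $\Lambda$, consistently with \eqref{order}. A flux of modulus at least $E_*$ decreases in modulus by at least $E_*/2$. A smaller one ends below $2E_*<1$. Hence after $n_*$ rounds, where $n_*$ depends on $\Lambda$ and $C_\Lambda$, all fluxes are at most $1$. This ends the cycle.

\emph{Verification of (I4).} Apart from $\sum E_i\delta_{y_i}$, all terms in \eqref{Ldef} have local mass at most $C$; for $c_0$ see the next subsection. Since $|\langle\LL,\theta_i\rangle|\le4$, we get $|E_i|\le C\Lambda^2$. Next,
\[
\LL=\sum_i\big(\theta_i\LL-\langle\LL,\theta_i\rangle\delta_{y_i}\big)+\sum_{\rm edges}\Phi_{ii'}(\delta_{y_i}-\delta_{y_{i'}}).
\]
This is the divergence of a current of local mass at most $C\Lambda^3$. We define $C_\Lambda$ by these two bounds, which do not involve $n_*$. Property (I3) holds with the transported territories as the partition. Finally we fix $n_*$, and then $\kappa$, $A$ and $d$. This proves proposition \ref{cycle}.\qed

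\subsection{Conclusion}

\begin{proof}[Proof of proposition \ref{mp}]
Put $M=10\sigma^{-100}$ and $\lambda=\lceil\sigma^{-45}\rceil$. We start at a time before $I+[-M,M]$, when the given solution vanishes. In every cell place the same standard set, with the moments of $N1_Q$. Near each point of $\Lambda\mathbb Z^2$ let a dipole of size $1$ idle. We make all choices $\Lambda$-periodic, so that the motion is periodic too, and we discard the initial time $Wd$.

Then (I1) and (I3) hold. So does (I2), with $B=\sum_Q\BB[\eta*((\nu_p-N)1_Q)]+o(1)$, where $\nu_p$ refers to the standard sets. The correction $o(1)$ exists because a smooth $\Lambda$-periodic function of zero mean is $\curl\div$ of a periodic symmetric tensor. We have $E_i=o(1)$. Choose $c_0$ so that $\LL$ has zero mean. Then $c_0$ is bounded independently of $\Lambda$, and $\langle\LL,\theta_i\rangle=0$ by periodicity. As above, this gives (I4).

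Apply proposition \ref{cycle} until the interval $I+[-M,M]$ is covered. We obtain a solution $(u,R_u,\rho_u,\phi_u,\ep)$ of \eqref{ER}--\eqref{EB} satisfying \eqref{uEB}. By \eqref{ulip} and the bound on $w$,
\[
|u-v|\le C\sigma^{-1},\qquad[u]_*\le C\sigma^{-2}.
\]

It remains to switch this solution on and off. Outside $I$ we have $v=0$, so $\bar u=\PP\div B$. Let $k$ be the compactly supported solution of $\Delta k=\delta-\eta$. Then, outside $I$,
\[
u=\PP\div B_u,\qquad B_u=B+2\na^{\rm sym}(k*u),\qquad|B_u|\le C\sigma^{-1}.
\]
Take a smooth function $0\le m(t)\le1$ which equals $1$ near $I$, is supported in $I+[-M,M]$, and satisfies $|\dot m|\le\sigma^{100}$. Define $\tilde t(t)$ by $d\tilde t/dt=m$ and $\tilde t=t$ on $I$. With $u,R_u,B_u,\rho_u,\phi_u$ evaluated at time $\tilde t(t)$, put
\[
v'=mu,\qquad R'=m^2R_u-\dot mB_u,\qquad\rho'=m^2\rho_u,\qquad\phi'=m^3\phi_u,
\]
\[
\ep'=\ep+m\dot m\,(2\rho_u-B_u:\na u).
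\]
This tuple solves \eqref{ER}--\eqref{EB} and has the required support. We have $\ep'=\ep$ on $I$, and $|\ep'|\le C\sigma^{97}\le\ep_0$ outside $I$. Finally $|v'-v|\le M$ and $[v']_*\le\sigma^{-3}\le\lambda^{1/15}$, while $R',\rho',\phi'$ are bounded by $2\sigma^{80}\le\lambda^{-1}$.
\end{proof}

\appendix
\section{A compactly supported inverse of \texorpdfstring{$\curl\div$}{curl div}}

\begin{lem}\label{inv}
For each square in $\R^2$ there is a linear map $m\mapsto\BB[m]$, from molecules supported in the square to symmetric tensors supported within distance $5$ of it, such that $\curl\div\BB[m]=m$. For non-integer $\gamma>0$ it satisfies
\[
\|\BB[m]\|_{C^{\gamma+2}}\le C\|m\|_{C^\gamma},\qquad\|\BB[m]\|_{L^1}\le C\|m\|_{(C^1)^*}.
\]
If $f$ is a bounded force in the square with zero resultant and torque, then the distribution $\curl f$ has zero moments, the map extends to it, and $\|\BB[\curl f]\|_\infty\le C\|f\|_\infty$. The constants depend only on $\gamma$ and on the size of the square.
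\end{lem}

\begin{proof}
Let $k$ be the compactly supported solution of $\Delta k=\delta-\eta_1$. Then
\[
m=\curl\div\big(2\na^{\rm sym}\na^\perp(k*k*m)\big)+m_1,\qquad m_1=(2\eta_1-\eta_1*\eta_1)*m.
\]
The tensor in the first term satisfies the first estimate by Schauder theory. It satisfies the other two because $\na^2(k*k)$ and $\na^3(k*k)$ are integrable. The function $m_1$ is a smooth molecule, and each of its derivatives is bounded by each of the three norms on the right.

A smooth function of integral zero, compactly supported in a square, is the divergence of a smooth field compactly supported there. The field depends linearly and continuously on the function. Using this twice, we write $m_1=\pa_i\pa_jq_{ij}$. The moment against $|x|^2$ shows that $\operatorname{tr}q$ has integral zero, so $\operatorname{tr}q=\div h$. With $\mathsf D=\pa_1^2-\pa_2^2$,
\[
m_1=\tfrac12\Delta\div h+\tfrac12\mathsf D(q_{11}-q_{22})+\pa_1\pa_2(q_{12}+q_{21}).
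\]
Now $\Delta\pa_1=\pa_1\mathsf D+2\pa_2(\pa_1\pa_2)$ and $\Delta\pa_2=-\pa_2\mathsf D+2\pa_1(\pa_1\pa_2)$. So $m_1$ has the form
\[
\mathsf DB_{12}+\pa_1\pa_2(B_{22}-B_{11})=\curl\div B
\]
for a smooth, compactly supported symmetric tensor $B$.
\end{proof}

\end{document}
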